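\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[The rank conjecture for products of odd spheres]{The rank conjecture for products of odd-dimensional spheres with few distinct dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $(\Z/p)^r$ cannot act freely on a product of fewer than $r$ odd-dimensional spheres if $p>2^{\ell+1}$, where $\ell$ is the number of distinct dimensions among the factors. The number of spheres, the size of their dimensions and the action on cohomology are unrestricted.
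\end{abstract}

\maketitle

\section{Introduction}

Let $G=(\Z/p)^r$ act on a space $X$. The mod $p$ cohomology of the Borel construction is computed by a spectral sequence
\begin{equation}\label{borel}
E_2^{s,t}=H^s(G,H^t(X))\Longrightarrow H_G^{s+t}(X).
\end{equation}
If $X$ is a manifold and the action is free, the differentials must kill all classes of large degree. The \emph{rank conjecture}, which goes back to Conner \cite{Conner}, predicts that for a product of $k$ spheres this can happen only if $r\le k$. See \cite{AD} for a survey.

We consider products of odd-dimensional spheres. Our first result proves the conjecture above a bound on $p$ which involves neither $k$ nor the size of the spheres.

\begin{thm}\label{main1}
Let $X=(S^{n_1})^{k_1}\times\cdots\times(S^{n_\ell})^{k_\ell}$ with all $n_i$ odd, and let $p>2^{\ell+1}$ be a prime. Then $(\Z/p)^r$ acts freely on $X$ if and only if
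$$
r\le k_1+\cdots+k_\ell .
$$
\end{thm}

The conjecture is due to Smith \cite{Smith} for $k=1$ and to Heller \cite{Heller} for $k=2$. For spheres of a single dimension it was proved by Carlsson \cite{Carlsson} when the action on homology is trivial (see also Browder \cite{Browder}), and Adem and Browder \cite{AB} removed that hypothesis for odd $p$. For unequal dimensions, Hanke \cite{Hanke} proved it when $p>3\dim X$. Okutan and Yal\c{c}\i n \cite{OY} proved it when the dimensions exceed a bound depending on their differences, on $G$ and on $k$. VandeBogert \cite{VdB} has recently settled the prime $2$.

At a fixed odd prime, none of these results covers $(S^m)^a\times(S^n)^b$ for given $m\ne n$ and all $a$ and $b$. Theorem \ref{main1} does so for all odd $m$ and $n$ and every $p\ge 11$.

The proof gives a statement about stabilizers, and it uses only the cohomology ring of $X$. Suppose that this ring is an exterior algebra on finitely many generators of odd degree. Let $D$ consist of $0$ and the degrees of the generators. Define a function $\omega$ on $D$ by
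\begin{equation}\label{omega}
\omega(0)=1,\qquad
\omega(n)=\max\{\omega(a)+\omega(b)\ :\ a,b\in D,\ a+b<n\}\quad (n>0),
\end{equation}
and let $\omega(X)$ be its largest value. If the generators have $\ell$ distinct degrees, then $\omega(X)\le 2^\ell$.

\begin{thm}\label{main2}
Let $G=(\Z/p)^r$ and let $X$ be a finite-dimensional $G$-CW complex or a topological manifold with a continuous $G$-action. Suppose that $H^*(X;\Z_{(p)})$ is an exterior algebra on $k$ generators of odd degree and that $p>2\omega(X)$. Then some point of $X$ has a stabilizer of rank at least $r-k$.
\end{thm}

Theorem \ref{main1} follows, since $(\Z/p)^k$ acts freely on a product of $k$ odd spheres by rotations. Other estimates for $\omega(X)$ give further cases, including compact Lie groups; see Corollary \ref{cases}. We do not prove the full conjecture: even-dimensional spheres and odd primes $p<2\omega(X)$ are not treated here.

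The model for our argument is Halperin's proof of the corresponding statement for torus actions \cite{Halperin}. There the Borel construction has a commutative cochain model with $k$ odd generators, and Krull's height theorem is applied to the polynomial parts of their differentials. Hanke uses tame homotopy theory to obtain such a model mod $p$, and this is why $\dim X$ enters his bound. We work with an $E_\infty$-model in all degrees instead. It has infinitely many extra cells, and each could impose a further equation. However, each extra cell involves at least $p$ copies of a single generator, and the extra cells satisfy a vanishing line. We combine these two facts into a rational grading which shows that no further equation arises.

Section 2 collects what we need about $E_\infty$-algebras and proves the vanishing line. In section 3 we construct the model. Section 4 contains the estimate on its differential, and in section 5 we deduce Theorem \ref{main2}.

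\section{Background}

From now on $p$ is odd. Coefficients are in $\F$ unless otherwise indicated, and differentials raise degree. We write $\Lambda(W)$ for the free graded commutative algebra on a graded set $W$.

An \emph{algebra} will mean an algebra over the Barratt--Eccles operad $\E$. We use the following facts from \cite{BF}.
\begin{enumerate}
\item The complex $\E(m)$ is a free $\Sigma_m$-resolution of $\F$, lying in degrees $\le 0$, and $\E(0)=\E(1)=\F$. The degree zero part of $\E$ is the associative operad. Commutative differential graded algebras are algebras.
\item Normalized cochains $C^*(Y)$ form an algebra, naturally in $Y$, and the underlying associative product is the cup product.
\item The operad $\E$ has a diagonal, so a tensor product of algebras is an algebra.
\item Algebras form a model category, with the quasi-isomorphisms as weak equivalences and the surjections as fibrations.
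\end{enumerate}
A \emph{cell algebra} is obtained from $\F$ by successively adjoining free generators, called cells, whose boundaries have already been constructed.

\begin{rem}\label{pushouts}
We also need two results on colimits from \cite[\S 3]{Mandell}. The homotopy theory of algebras does not depend on the choice of $E_\infty$-operad \cite[\S 12.5]{Fresse}, so they hold for $\E$. First, the cohomology of a coproduct of cell algebras is the tensor product of their cohomologies. Second, if $A$ is augmented and $\Sigma A$ is the homotopy pushout of $\F\leftarrow A\to\F$, there is a convergent spectral sequence
$$
\Tor^{H^*A}(\F,\F)\Longrightarrow H^*(\Sigma A).
$$
\end{rem}

Let $\Gamma=\N^c$ with the lexicographic order; this is a well-ordering. A \emph{filtration} of an algebra $A$ is an increasing, exhaustive family of subcomplexes $F_\gamma A$, $\gamma\in\Gamma$, such that $1\in F_0A$ and the operations of $\E$ add filtrations. We write $F_{<\gamma}A$ for the union of the earlier terms and put $\gr_\gamma A=F_\gamma A/F_{<\gamma}A$. Then $\gr A$ is again an algebra.

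\begin{lem}\label{refine}
Let $A$ be a filtered algebra in non-negative degrees. Suppose that the groups $H^m(\gr_\gamma A)$ carry increasing, exhaustive filtrations indexed by $j\ge0$, such that products add filtrations and $1$ has filtration $0$. Then $A$ has a natural filtration indexed by $\Gamma\times\N\times\N$ with the following property. The complex $\gr_{(\gamma,m,j)}A$ vanishes above degree $m$, and its cohomology is the $j$-th graded piece of $H^m(\gr_\gamma A)$, placed in degree $m$. These identifications respect products.
\end{lem}

\begin{proof}
Consider the subcomplex of $\gr_\gamma A$ consisting of all elements of degree less than $m$, together with the cocycles of degree $m$ whose class has filtration at most $j$. Let $F_{(\gamma,m,j)}A$ be its preimage in $F_\gamma A$. The graded pieces are as described.

An operation of $\E$ has degree $\le0$. Applied to homogeneous elements of such subcomplexes, with indices $(\gamma_i,m_i,j_i)$, it therefore gives an element of degree at most $\sum m_i$. This degree is attained only if the operation has degree zero and each input has degree $m_i$. In that case the inputs are cocycles, and the output is a cocycle representing a multiple of the product of their classes. Hence operations add filtrations.
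\end{proof}

When the filtration of cohomology is trivial, we omit $j$ and speak of \emph{refining by degree}.

\begin{rem}\label{coefficients}
If a finite group $K$ acts on a filtered algebra $A$, then
$$
C^*(K,A)=(C^*(EK)\otimes A)^K
$$
is a filtered algebra with associated graded $C^*(K,\gr A)$. Suppose that the filtration was produced by Lemma \ref{refine}. Then projection to the top degree in each piece is an equivariant quasi-isomorphism of algebras $\gr A\to H^*(\gr A)$. If $K$ acts trivially on the target, we obtain an isomorphism of rings
$$
H^*(\gr C^*(K,A))\cong H^*(K)\otimes H^*(\gr A).
$$
\end{rem}

The next result is the vanishing line. Bounding cells by means of iterated bar constructions is a known technique; see \cite{BM} and \cite{GKRW}.

\begin{lem}\label{cells}
Let $w$ be a symbol of positive degree. Put $q=1$ if $|w|$ is odd and $q=2$ if $|w|$ is even. There is a cell algebra $M(w)$, with an additional grading by length, and a length-preserving quasi-isomorphism $M(w)\to\Lambda(w)$ such that:

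(a) there is one cell $w$ of length $1$;

(b) every other cell has length $m\ge p$ and degree $m|w|-e$ with $e\ge q(m-1)$.
\end{lem}

\begin{proof}
Changing $|w|$ by an even number only regrades everything, so assume $|w|=q$. Start with the free algebra on $w$. Suppose that the map to $\Lambda(w)$ is a quasi-isomorphism in lengths less than $m$. It is onto in cohomology in length $m$, and we adjoin cells of length $m$ to kill a basis of the kernel. For $2\le m<p$ no cell is needed. Indeed, $m!$ is invertible, so the cohomology of $\E(m)\otimes_{\Sigma_m}(\F w)^{\otimes m}$ is the length $m$ part of $\Lambda(w)$.

It remains to show that all cells have degree at most $q$. Let $Q$ be the functor of indecomposables on augmented algebras. It is left Quillen, since its right adjoint, the trivial square-zero extension, preserves surjections and quasi-isomorphisms. The boundary of each cell of $M(w)$ is decomposable, so the cells form a basis for the cohomology of the derived indecomposables $\mathbf LQ\Lambda(w)$. Moreover, $\mathbf LQ(\Sigma A)$ is $\mathbf LQ(A)$ with degrees lowered by one.

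The $\Tor$ of an exterior algebra on a class of degree $1$ lies in total degree $0$. The $\Tor$ of a polynomial algebra on a class of degree $2$ is exterior on a class of total degree $1$. By Remark \ref{pushouts}, the cohomology of $\Sigma^q\Lambda(w)$ therefore lies in degree $0$. A free algebra on cells of degree $\le0$ lies in degrees $\le0$, so the usual process of killing cohomology gives a cell model for $\Sigma^q\Lambda(w)$ with all cells in degrees $\le0$. Thus $\mathbf LQ\Lambda(w)$ has no cohomology above degree $q$.
\end{proof}

\begin{rem}\label{contraction}
Let $W$ be a finite ordered set of symbols of positive degree, which we call \emph{letters}. Let $(M,d_0)$ be the coproduct of the $M(w)$ for $w\in W$. By Remark \ref{pushouts} the map
$$
\rho:M\longrightarrow\Lambda(W)
$$
is a quasi-isomorphism. Cells other than letters will be called \emph{higher cells}.

The length gradings of the factors give $M$ a grading by $\N^W$, which we call \emph{content}. An element of content $(c_w)$ and degree $\sum c_w|w|-e$ is said to have \emph{homological degree} $e$. Always $e\ge0$. The differential $d_0$ preserves content and lowers $e$ by one.

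Let $\iota:\Lambda(W)\to M$ be the linear section of $\rho$ given by ordered products of letters. Since we work over a field, we can choose a linear map $h:M\to M$ which preserves content, raises $e$ by one, and satisfies
\begin{equation}\label{homotopy}
d_0h+hd_0=1-\iota\rho,\qquad h^2=0,\qquad h\iota=0 .
\end{equation}
\end{rem}

\section{A filtered model for the Borel construction}

In this section and the next, $X$ is any $G$-space such that $H^*(X)$ is an exterior algebra on finitely many generators of odd degree. Let $V$ be the graded $G$-module of indecomposables of $H^*(X)$. We fix a decomposition
$$
G=G_0\times G_1
$$
in which $G_0$ acts trivially on $H^*(X)$. Write $r_0$ and $r_1$ for the ranks of the factors, and
$$
H^*(G_0)=\Lambda(s_i,t_i:1\le i\le r_0),\qquad
H^*(G_1)=\Lambda(s'_i,t'_i:1\le i\le r_1),
$$
where $s_i,s'_i$ have degree $1$ and $t_i,t'_i$ have degree $2$.

Let $I$ be the augmentation ideal of $\F[G_1]$. In each degree $n$, choose a basis of $V^n$ adapted to the filtration by the $I^mV^n$, and lift it to $H^n(X)$. This gives exterior generators $x$ for $H^*(X)$. The \emph{depth} of $x$ is the largest $m$ such that its class lies in $I^mV$. The number of generators of depth zero is the dimension of the coinvariants $V_G$.

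For $x$ of degree $n$ put $j(x)=c_n-\operatorname{depth}(x)$. We choose the integers $c_n$ inductively, so large that $j(x)\ge1$ and
\begin{equation}\label{large}
j(x)>j(x_1)+\cdots+j(x_b)\quad\text{whenever } b\ge2\text{ and }|x_1|+\cdots+|x_b|=|x|.
\end{equation}
Repetitions among the $x_i$ are allowed. Extending $j$ additively to monomials defines a multiplicative filtration of $H^*(X)$. For $g\in G_1$, the element $gx-x$ is a combination of deeper generators and decomposable monomials. So $G_1$ preserves this filtration and acts trivially on the associated graded ring.

Let $W$ consist of the $s'_i,t'_i,s_i,t_i$ and the generators $x$, ordered with the primed letters first. Give the letters \emph{weights} in $\N^4$ by
\begin{gather*}
\nu(s'_i)=(0,0,0,1),\quad \nu(t'_i)=(0,0,0,2),\quad
\nu(s_i)=(0,1,0,1),\quad \nu(t_i)=(0,2,0,2),\\
\nu(x)=(|x|,|x|,j(x),|x|).
\end{gather*}
The last coordinate is always the degree. Now put
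$$
B_0=C^*(G_0,C^*(X)),\qquad B=C^*(G_1,B_0).
$$
By the Eilenberg--Zilber theorem, $H^*(B)\cong H^*_G(X)$ as algebras over $H^*(G)$.

\begin{prop}\label{filtration}
The algebra $B$ has a filtration indexed by $\N^4$ such that
$$
H^*(\gr B)\cong\Lambda(W),
$$
with each letter $w$ lying in $H^*(\gr_{\nu(w)}B)$.
\end{prop}

\begin{proof}
Refine the trivial filtration of $C^*(X)$ by degree. By Remark \ref{coefficients}, this gives a filtration of $B_0$ with $H^*(\gr B_0)=H^*(G_0)\otimes H^*(X)$. Refine it by Lemma \ref{refine}, using the filtration by $j$ on the second factor. The result is a $G_1$-stable filtration of $B_0$ indexed by $\N^3$, and $G_1$ acts trivially on $H^*(\gr B_0)$. Apply Remark \ref{coefficients} to $G_1$ and refine by degree once more.
\end{proof}

Let $M$ be the algebra of Remark \ref{contraction} for this set of letters. Weight extends additively to contents, and we filter $M$ by weight. Let $M'\subseteq M$ be the coproduct of the $M(w)$ for the primed letters. It is the span of the elements whose weight has the form $(0,0,0,*)$.

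We extend scalars to
$$
S=\F[\lambda_1,\dots,\lambda_{r_0}],
$$
where each $\lambda_i$ is a cocycle of degree $2$ and weight zero. The maps $d_0,\rho,\iota,h$ are extended $S$-linearly. The purpose of $S$ is to let us expand the model about a variable point of the affine space with coordinates $t_i$. Let $T_i\in B$ be a cocycle inflated from $BG_0$ which represents $t_i$.

The following construction adapts the filtered models of Halperin and Stasheff \cite{HS}.

\begin{prop}\label{model}
There is an $S$-linear derivation $\delta$ of $S\otimes M$ such that $d=d_0+\delta$ is a differential, and there is a filtered quasi-isomorphism of algebras over $S$
$$
f:(S\otimes M,d)\longrightarrow S\otimes B,
$$
with the following properties.

(a) The derivation $\delta$ strictly lowers weight, and $h\delta y=0$ for every cell $y$.

(b) For each letter $w$, the element $f(w)$ represents $w$ in $S\otimes H^*(\gr B)$.

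(c) The derivation $\delta$ vanishes on $s_i,t_i,s'_i,t'_i$, and $f(t_i)=T_i-\lambda_i$.

(d) We have $\delta(M')\subseteq M'$.

(e) Any element of $S\otimes M$ can be changed by a $d$-boundary so as to lie in $\ker h$.
\end{prop}

\begin{proof}
We use induction on weight. Suppose that $d$ and $f$ have been defined on all cells of weight less than $\gamma$, and hence on the subalgebra these cells generate. In each weight less than $\gamma$, the map $\gr f$ is a quasi-isomorphism by (b). Since the weights are well-ordered, $f$ is a quasi-isomorphism on $F_{<\gamma}$.

Statement (e) holds within $F_{<\gamma}$. Indeed, by (\ref{homotopy}),
$$
v-dhv=(\iota\rho v+hd_0v)-\delta hv .
$$
The bracket lies in $\ker h$, and the top weight of $\delta hv$ is less than that of $v$. So induction on the top weight applies.

Let $y$ be a cell of weight $\gamma=(\gamma_1,\dots,\gamma_4)$ and put $u=d_0y$. Then $u$ involves only cells of smaller weight, and $du=\delta u\in F_{<\gamma}$. We first choose $\beta\in S\otimes F_\gamma B$ such that
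$$
c=f(u)-d\beta\in S\otimes F_{<\gamma}B .
$$
If $y$ is a letter, then $u=0$ and we take for $\beta$ a representative of $y$. If $y$ is a higher cell, its homological degree is at least $p-1\ge2$, so $u$ has degree less than $\gamma_4$. The cohomology of $S\otimes\gr_\gamma B$ vanishes in such degrees. Hence the cocycle defined by $f(u)$ is a boundary there, and this gives $\beta$.

Now $dc=f(du)$. As $f$ is a quasi-isomorphism on $F_{<\gamma}$, there are elements $v\in S\otimes F_{<\gamma}M$ and $\beta'\in S\otimes F_{<\gamma}B$ with
$$
dv=-du,\qquad c+f(v)=d\beta'.
$$
By (e) we may assume that $hv=0$. Define $\delta y=v$ and $f(y)=\beta+\beta'$. Then $d^2y=0$ and $df(y)=f(dy)$, which completes the inductive step.

The cells of $M'$ come first in the induction. For them we carry out the construction over $\F$ before extending scalars, and this gives (d). The letters in (c) are represented by cocycles inflated from $BG_0$ or $BG_1$, so for them we may take $v=\beta'=0$. Since $\lambda_i$ has weight zero, $T_i-\lambda_i$ is an admissible choice of $\beta$ for $t_i$.
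\end{proof}

\section{The estimate on the differential}

In this section we assume that $p>2\omega(X)$. For each exterior generator $x$, let
$$
a_x\in S
$$
be the coefficient of $1$ in $\rho\delta x\in S\otimes\Lambda(W)$. It is homogeneous of degree $|x|+1$. Let $\fa\subseteq S$ be the ideal generated by the $a_x$ with $x$ of depth zero, and put $R=S/\fa$. Our aim is to control $d$ on $R\otimes M$.

Assign a rational number, its \emph{order}, to each letter:
\begin{gather*}
\varphi(s'_i)=1,\qquad \varphi(t'_i)=2,\qquad
\varphi(s_i)=1-\frac2p,\qquad \varphi(t_i)=2-\frac3p,\\
\varphi(x)=1-\frac{2\omega(|x|)}p .
\end{gather*}
All of these numbers are positive; this is the only use of the hypothesis on $p$. An element of content $(c_w)$ and homological degree $e$ is given order $\sum c_w\varphi(w)-e$, and scalars have order zero. We say that an element has order $\ge\alpha$ if all its homogeneous components do.

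The maps $\iota$ and $\rho$ preserve order, $d_0$ raises it by one, and $h$ lowers it by one. Every element of $S\otimes\Lambda(W)$ has order $\ge0$.

\begin{lem}\label{numerics}
(a) Every higher cell outside $M'$ has order at most $-1$.

(b) For each exterior generator $x$, the element $\rho\delta x-a_x$ has order $\ge\varphi(x)+1$.
\end{lem}

\begin{proof}
For (a) we use Lemma \ref{cells}. Let $m\ge p$ be the length of the cell. If its letter is odd, its order is at most $m(1-2/p)-(m-1)\le-1$. If its letter is $t_i$, its order is at most $m(2-3/p)-2(m-1)\le-1$.

For (b), let $n=|x|$ and consider a monomial other than $1$ occurring in $\rho\delta x$. It has even degree and weight less than $\nu(x)$. If it contains an even letter, its order is at least $2-3/p$. This exceeds $\varphi(x)+1$, because $\omega(n)\ge2$.

Otherwise it contains two odd letters. Let $a,b\in D$ be the first coordinates of their weights, so that $a+b\le n$. If $a+b<n$, then by (\ref{omega}) the order is at least
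$$
2-\frac{2(\omega(a)+\omega(b))}p\ \ge\ \varphi(x)+1 .
$$
If $a+b=n$, then $\{a,b\}=\{0,n\}$, since the non-zero elements of $D$ are odd. So one of the two letters is an exterior generator of degree $n$. The other is not an $s_i$, for then the second coordinate of the weight would exceed $n$. Hence it is an $s'_i$, and the order is again at least $\varphi(x)+1$.
\end{proof}

From now on we work in $R\otimes M$. Call a cell $y$, of order $\varphi(y)$, \emph{good} if $\delta y$ has order $\ge\varphi(y)+1$. On the subalgebra generated by good cells, the derivation $\delta$ raises order by at least one.

\begin{lem}\label{estimate}
Suppose that all cells of weight less than $\gamma$ are good. Let $v\in R\otimes F_{<\gamma}M$ satisfy $hv=0$. If $\rho v$ and $hdv$ have order $\ge\alpha$, then $v$ has order $\ge\alpha$ and $dv$ has order $\ge\alpha+1$.
\end{lem}

\begin{proof}
By (\ref{homotopy}),
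$$
v=\iota\rho v+hdv-h\delta v .
$$
Let $v'$ be the sum of the components of $v$ of order less than $\alpha$. The map $h\delta$ does not lower order, so $v'$ is a sum of components of $-h\delta v'$. But $h\delta$ strictly lowers weight. Hence $v'=0$, and the claim about $dv$ follows.
\end{proof}

The next proposition is the main step of the proof.

\begin{prop}\label{good}
Every cell is good.
\end{prop}

\begin{proof}
Let $y$ be a cell of weight $\gamma$, and assume that all cells of smaller weight are good. If $y$ lies in $M'$, it is good by Proposition \ref{model}(d), since order and degree agree on $M'$. If $y$ is $s_i$ or $t_i$, then $\delta y=0$.

Suppose that $y$ is a higher cell outside $M'$, and put $v=\delta y$. Then $hv=0$, and $\rho v$ has order $\ge0\ge\varphi(y)+1$ by Lemma \ref{numerics}(a). Also $dv=-\delta d_0y$ has order $\ge\varphi(y)+2$, because $d_0y$ involves only cells of smaller weight. Lemma \ref{estimate} shows that $y$ is good.

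There remain the exterior generators. Let $U$ be the span of those of weight $\gamma=(n,n,j,n)$, and let $m$ be their depth. For such a generator $x$, the element $\delta x-a_x$ is a cocycle in $\ker h$. By Lemmas \ref{numerics}(b) and \ref{estimate},
\begin{equation}\label{almost}
\delta x-a_x\ \text{ has order }\ge\varphi(x)+1 .
\end{equation}
Extend $x\mapsto a_x$ to a linear map $a:U\to R$. We must show that $a=0$. For $m=0$ this holds by the definition of $R$. If $G$ acts trivially on $V$, the proof is now complete.

Suppose that $m\ge1$. Let $z$ be an exterior generator of degree $n$ and depth $m-1$, so that $\nu(z)=(n,n,j+1,n)$. We will extract the vanishing of $a$ from the equation $d^2z=0$.

Working over $S$ for the moment, write
$$
\delta z=u+v,
$$
where $v\in F_{<\gamma}$ and $u$ is the sum of the components of weight at least $\gamma$. Both $u$ and $v$ lie in $\ker h$. By (\ref{large}), the content of each component of $u$ consists of one letter from $U$ together with primed letters. Note also that $F_{<\gamma}M$ is spanned by the contents whose first three weight coordinates are less than $(n,n,j)$, so it is stable under multiplication by primed letters. As $u$ has degree $n+1$, we have
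$$
u_0:=\iota\rho u=\sum_i s'_i\cdot\theta_i(z)
$$
for some elements $\theta_i(z)\in U$.

We claim that $u=u_0$. Both $du=-dv$ and $\delta u_0$ lie in $F_{<\gamma}$. By (\ref{homotopy}),
$$
u-u_0=hd_0u\equiv-h\delta(u-u_0)\pmod{F_{<\gamma}} .
$$
Since $u-u_0$ has no component in $F_{<\gamma}$, inspection of its top weight proves the claim.

Next we identify the $\theta_i(z)$. Write $P_b=F_{(n,n,b)}B_0$. By the construction in Proposition \ref{filtration} and by (\ref{large}), the quotient $P_{j+1}/P_{j-1}$ is the $G_1$-module $I^{m-1}V^n/I^{m+1}V^n$, placed in degree $n$. Its submodule $P_j/P_{j-1}$ is $I^mV^n/I^{m+1}V^n\cong U$. We have $df(z)=f(u)+f(v)$, and $f(v)$ lies in $S\otimes C^*(G_1,P_{j-1})$. Hence $\sum s'_i\otimes\theta_i(z)$ is the image of $z$ under the connecting homomorphism
$$
H^0(G_1,I^{m-1}V^n/I^mV^n)\longrightarrow H^1(G_1,U)=\operatorname{Hom}(G_1,U).
$$
Up to sign, this image is $g\mapsto(g-1)z$. It follows that the $\theta_i(z)$ span $U$ as $i$ and $z$ vary.

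Now return to $R\otimes M$ and put
$$
\sigma=\sum_i a(\theta_i(z))\,s'_i .
$$
By (\ref{almost}), the element $dv=-du=\sum s'_i\cdot\delta\theta_i(z)$ is the sum of $\sigma$ and an element of order $\ge2$. Since $h\sigma=0$, we see that $hdv$ has order $\ge1$. Lemma \ref{numerics}(b), applied to $z$, shows that $\rho(v-a_z)$ has order $\ge1$. We may therefore apply Lemma \ref{estimate} to $v-a_z$, and we find that $dv$ has order $\ge2$. But $\sigma$ is homogeneous of order $1$, so $\sigma=0$. Thus $a(\theta_i(z))=0$ for all $i$ and $z$, and $a=0$.
\end{proof}

\section{The rank conjecture}

We first translate Proposition \ref{good} into a statement about the edge homomorphism of (\ref{borel}). It requires no finiteness hypothesis on $X$ beyond the one on its cohomology.

\begin{thm}\label{krull}
Let $G=G_0\times G_1$ be an elementary abelian $p$-group acting on a space $X$. Suppose that $H^*(X)$ is an exterior algebra on finitely many generators of odd degree, with module of indecomposables $V$. Suppose also that $G_0$ acts trivially on $H^*(X)$ and that $p>2\omega(X)$. Then the kernel $J$ of
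$$
\F[t_1,\dots,t_{r_0}]\longrightarrow H^*_G(X)
$$
is contained in an ideal generated by $\dim V_G$ homogeneous elements of positive degree. In particular, the image has Krull dimension at least $r_0-\dim V_G$.
\end{thm}

\begin{proof}
Let $P\in J$ be homogeneous and put
$$
\xi=\iota\bigl(P(t_1+\lambda_1,\dots,t_{r_0}+\lambda_{r_0})\bigr)\in S\otimes M .
$$
By Proposition \ref{model}(c), $\xi$ is a cocycle, and $f(\xi)$ represents the image of $P$ in $S\otimes H^*_G(X)$, which is zero. Since $f$ is a quasi-isomorphism, $\xi=dv$ for some $v$. By Proposition \ref{model}(e) we may assume that $hv=0$.

Reduce modulo $\fa$. The element $\rho v$ has order $\ge0$, and $hdv=h\xi=0$. By Proposition \ref{good} and Lemma \ref{estimate}, $\xi=dv$ has order $\ge1$. So its constant term $P(\lambda_1,\dots,\lambda_{r_0})$ vanishes in $R$.

Thus the isomorphism $t_i\mapsto\lambda_i$ carries $J$ into $\fa$, which is generated by $\dim V_G$ homogeneous elements of positive degree. The last assertion follows from Krull's height theorem.
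\end{proof}

It remains to account for the part of $G$ which acts non-trivially on cohomology. As in \cite{AB}, we use integral representations for this.

\begin{lem}\label{lattice}
Let $(\Z/p)^{r_1}$ act faithfully on a free $\Z_{(p)}$-module $L$ of rank $k$, with $p$ odd. Then the coinvariants of $L/pL$ have dimension at most $k-r_1$.
\end{lem}

\begin{proof}
The representation $L\otimes\Q$ is a sum of $b$ trivial representations and $c$ non-trivial irreducible ones. Each of the latter is $\Q(\zeta_p)$, with the group acting through a quotient of order $p$. Hence $k=b+c(p-1)$, and faithfulness gives $c\ge r_1$.

Intersect $L$ with a composition series of $L\otimes\Q$. Each successive quotient is free of rank one over $\Z_{(p)}$ or over the discrete valuation ring $\Z_{(p)}[\zeta_p]$, so its coinvariants mod $p$ have dimension one. Coinvariants are right exact. The dimension in question is therefore at most $b+c=k-(p-2)c\le k-r_1$.
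\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $L$ be the module of indecomposables of $H^*(X;\Z_{(p)})$. It is free of rank $k$, and $V=L/pL$. Let $G_0$ be the kernel of the action on $L$, and let $G_1$ be a complement. The finite group $G_0$ acts unipotently on the torsion-free module $H^*(X;\Z_{(p)})$, hence trivially. By Theorem \ref{krull} and Lemma \ref{lattice}, $H^*_G(X)$ contains a finitely generated graded subring of Krull dimension at least
$$
r_0-(k-r_1)=r-k .
$$

If the action is free, then $H_G^*(X)=H^*(X/G)$ vanishes in large degrees, and so $r\le k$. In general we use Quillen's theorem \cite[Theorem 7.7]{Quillen}. It applies to a paracompact $G$-space of finite cohomological dimension with finite-dimensional mod $p$ cohomology. It says that the order of the pole at $1$ of the Poincar\'e series of $H_G^*(X)$ is the largest rank of a subgroup of $G$ with a fixed point. The subring above shows that this order is at least $r-k$.
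\end{proof}

\begin{cor}\label{cases}
Let $X$ be a product of $k$ spheres whose distinct dimensions are the odd numbers $n_1<\cdots<n_\ell$. The largest $r$ for which $(\Z/p)^r$ acts freely on $X$ is $k$ in each of the following cases:

(a) $p>2^{\ell+1}$;

(b) $p>2\ell+2$ and $n_\ell<2n_1$;

(c) $p>2n_\ell+2$, or $p>n_\ell+1$ and $n_1\ge3$.

Similarly, let $K$ be a simply connected compact Lie group, and let $p$ exceed twice the Coxeter number of each simple factor. Then the largest $r$ for which $(\Z/p)^r$ acts freely on the underlying manifold of $K$ is the rank of $K$.
\end{cor}

\begin{proof}
The lower bounds come from rotations and from translations by a maximal torus. For the upper bounds, we estimate $\omega$ by induction from (\ref{omega}) and apply Theorem \ref{main2}.

In general $\omega(n_i)\le2^i$, which gives (a). If $n_\ell<2n_1$, then one of $a,b$ in (\ref{omega}) is zero. So $\omega(n_i)=i+1$, which gives (b). We always have $\omega(n)\le n+1$. If $1\notin D$, then $\omega(n)\le(n+1)/2$ for $n>0$; here we use that $b\le n-2$ when $a=0$ and $b\ne0$. This gives (c).

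Finally, let $N$ be the largest Coxeter number of a simple factor of $K$. For $p>N$ the ring $H^*(K;\Z_{(p)})$ is exterior on $\operatorname{rank}K$ generators of odd degrees between $3$ and $2N-1$; see \cite{Borel}. The last estimate gives $\omega(K)\le N$.
\end{proof}

\end{document}
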